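\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}{Corollary}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dG}{\hat{G}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[The Arthur--Ramanujan conjecture for classical groups]
{On the Arthur--Ramanujan conjecture for classical groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split symplectic or special orthogonal group over a global
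function field of odd characteristic, and let $\pi$ be a cuspidal or residual
automorphic representation of $G$, of arbitrary level. We show that the Satake
parameters of $\pi$ are those of a sum of pairwise distinct self-dual Speh
representations. We deduce Arthur's form of the Ramanujan conjecture, at the
unramified places, for the whole $L^2$-spectrum of $G$.

The proof takes successive residues of Eisenstein series on larger groups of
the same series, in an order which keeps the zeroes of $L$-functions away from
the relevant poles, and then uses the unitarity of the local factors of these
residues.
\end{abstract}

\maketitle

\section{Statement of the results}

\subsection{On classical groups}
Let $F$ be a global function field of odd characteristic, with field of
constants $\mathbb{F}_q$ and ring of ad\`eles $\bbA$. The residue field at a
place $v$ has $q_v$ elements. We fix one of the three series of split groups
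\[
G_m=Sp(2m),\qquad G_m=SO(2m+1),\qquad G_m=SO(2m)\quad(m\neq1),
\]
where $G_0$ is the trivial group. The dual group $\dG_m$ is, respectively,
$SO(2m+1,\bbC)$, $Sp(2m,\bbC)$ or $SO(2m,\bbC)$. We embed it in $GL(N,\bbC)$
by its standard representation. Put $K_v=G_m(\mathcal{O}_v)$ and
$K=\prod_vK_v$.

\subsection{The automorphic space}
By a \emph{discrete representation} of $G_m$ we mean the space
$\pi\cong\otimes'_v\pi_v$ of smooth vectors in an irreducible closed subspace
of $L^2(G_m(F)\backslash G_m(\bbA))$. Let $S(\pi)$ be the finite set of places
at which $\pi_v$ has no nonzero $K_v$-fixed vector. For $v\notin S(\pi)$ let
$c_v(\pi)$ be the Satake parameter of $\pi_v$. It is a semisimple conjugacy
class of $\dG_m$, and we often identify it with its multiset of $N$
eigenvalues. The same notation is used for general linear groups.

\subsection{The spectral side}
\begin{defn}
For an algebraic homomorphism $\rho:SL(2,\bbC)\to\dG_m$, let $\Xi_v(\rho)$ be
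the set of conjugates of the elements
\[
k\cdot\rho\big(\diag(q_v^{1/2},q_v^{-1/2})\big),
\]
where $k$ lies in a compact subgroup of the centralizer of $\rho$ in $\dG_m$.
When $G_m=SO(2m)$ we allow conjugation by $O(2m,\bbC)$.
\end{defn}

Arthur's conjectures \cite{A1} predict that for each discrete representation
$\pi$ there is a single $\rho$ such that $c_v(\pi)\in\Xi_v(\rho)$ for all
$v\notin S(\pi)$. This is the Arthur--Ramanujan conjecture; see \cite{Cl}, and
\cite[Section 3]{GLR} for function fields. They also predict that the global
parameter of $\pi$ is elliptic. For a classical group this means that its
irreducible summands are self-dual and pairwise distinct.

\subsection{Statements}
No assumption is made below on the ramification of $\pi$, on its genericity,
or on its cuspidal support.

\begin{thmintro}\label{thm:Speh}
Let $\pi$ be a discrete representation of $G_m$. There are pairwise distinct
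pairs $(\tau_1,b_1),\dots,(\tau_n,b_n)$, where $b_j$ is a positive integer and
$\tau_j$ is a self-dual unitary cuspidal automorphic representation of
$GL(r_j,\bbA)$ unramified outside $S(\pi)$, such that for all $v\notin S(\pi)$
\[
c_v(\pi)=\bigoplus_{j=1}^n c_v(\tau_j)\otimes
\diag\big(q_v^{(b_j-1)/2},q_v^{(b_j-3)/2},\dots,q_v^{(1-b_j)/2}\big).
\]
\end{thmintro}

\begin{thmintro}\label{thm:AR}
The Arthur--Ramanujan conjecture holds for $G_m$. More precisely, for $\pi$ as
above there is a homomorphism $\rho:SL(2,\bbC)\to\dG_m$, isomorphic in
$GL(N,\bbC)$ to $\bigoplus_j\bbC^{r_j}\otimes\Sym^{b_j-1}$, such that
$c_v(\pi)\in\Xi_v(\rho)$ for all $v\notin S(\pi)$.
\end{thmintro}

\begin{corintro}\label{cor:L2}
For every place $v$, the spectrum of the spherical Hecke algebra at $v$ on
$L^2(G_m(F)\backslash G_m(\bbA))^{K_v}$ is contained in
$\bigcup_\rho\Xi_v(\rho)$.
\end{corintro}

\begin{corintro}\label{cor:elliptic}
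If a discrete representation is tempered at one unramified place, then it is
cuspidal, and every global parameter attached to it by V.~Lafforgue has finite
centralizer in the dual group.
\end{corintro}

Over number fields, Theorem \ref{thm:Speh} is part of Arthur's classification
\cite{A2}, which rests on the stable twisted trace formula. Over function
fields, the case of $GL(r)$ follows from the work of L.~Lafforgue \cite{LL}
and Moeglin--Waldspurger \cite{MW1}, and globally generic cusp forms on
classical groups were treated by Lomel\'i \cite{Lo}. For general groups,
Sawin--Templier \cite{ST} and Ciubotaru--Harris \cite{CH} proved temperedness
under local hypotheses, Kazhdan--Okounkov \cite{KO} determined the spherical
spectrum attached to the trivial character of the torus, and
Gaitsgory--Lafforgue--Raskin \cite{GLR} proposed a geometric approach at
trivial level.

The closest results are in two recent preprints of OpenAI. The first
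\cite{O1} establishes the Arthur--Ramanujan conjecture for \emph{cusp forms} of
any level on split semisimple groups. The second \cite{O2} deduces global
Arthur parameters for cusp forms, and does not assert that they are elliptic.
For classical groups we go further in two respects: we treat the residual
spectrum, and hence all of $L^2$, and we prove the ellipticity statement of
Theorem \ref{thm:Speh}. In particular, any Arthur parameter of $\pi$ with
values in the dual group has finite centralizer. We do not use \cite{O1,O2},
so the cuspidal case receives an independent proof.

We do not prove a multiplicity formula. Nor do we prove that each
$\tau_j\boxtimes\Sym^{b_j-1}$ has globally the same type, orthogonal or
symplectic, as $\dG_m$. We prove the local form of this sign condition at the
unramified places, which is what Theorem \ref{thm:AR} requires.

The method takes up a theme in the work of De Martino, Heiermann and Opdam \cite{DHO}.
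In the quotients of $L$-functions by which intertwining operators act, they
separate the poles, which produce square-integrable residues, from the zeroes,
which must be shown not to interfere. The unitarity of the local factors of the
residues then comes as a corollary. In their setting the inducing datum is a
character, so its parameter is known. Here we induce from a representation
whose parameter is unknown, and use residues and their unitarity to determine it. The
quotient of $L$-functions telescopes into a product over the jumps of the
parameter (Lemma \ref{lem:telescope}). A jump with no other jump shortly above
it forces a pole. This pole is simple and its residue is square-integrable, and
passing to the residue raises the jump by one (Proposition \ref{prop:push}). In
this way all the jumps can be moved far apart, and then local unitarity
determines their position.

Some ingredients have earlier sources. Kim \cite{K} used the unitarity of
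residues to restrict the poles of $L$-functions. Residues which lengthen one
block of a known Arthur parameter were studied by Moeglin \cite{M2} and by
Jiang--Liu--Zhang \cite{JLZ}. Moving blocks far apart is a device from
Moeglin's construction of local packets \cite{M1}. Lemma \ref{lem:standard} is
a form of the argument behind the Langlands classification and Franke's
filtration \cite{Fr}.

Until Section \ref{s:even} we assume that $G_m$ is $Sp(2m)$ or $SO(2m+1)$.

\section{Cuspidal exponents and supports}\label{s:words}

\subsection{Letters and words}
A \emph{letter} is an irreducible cuspidal automorphic representation of some
$GL(r,\bbA)$. It can be written uniquely as $\tau[z]=\tau\otimes|\det|^z$ with
$\tau$ unitary and $z\in\bbR$. We call $\tau$ its \emph{type}, $r$ its
\emph{size} and $z$ its \emph{exponent}. Its contragredient is
$\tilde\tau[-z]$. A sequence $A$ of letters, with sizes $r_i$ and exponents
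$z_i$, has size $|A|=\sum r_i$ and, if it is not empty, \emph{mean}
$\sum r_iz_i/\sum r_i$. A \emph{segment} $\tau[a,b]$, with
$b-a\in\bbZ_{\geq0}$, is a sequence consisting of
$\tau[a],\tau[a+1],\dots,\tau[b]$ in some order.

Let $\varphi$ be an automorphic form on $G_m$ and let $P$ be a standard
parabolic subgroup, with Levi factor
$GL(r_1)\times\dots\times GL(r_t)\times G_{m_0}$. For $k\in K$, the normalized
constant term $x\mapsto\delta_P(x)^{-1/2}\varphi_P(xk)$ is an automorphic form
on this Levi factor. Its cuspidal part is a finite sum of components, indexed
by the isomorphism classes of irreducible cuspidal representations
$\ell_1\otimes\dots\otimes\ell_t\otimes\sigma$. Each component is a sum of
isotypic cusp forms multiplied by polynomials in the degrees of the $t$
determinants \cite[I.3]{MW2}. If a component is nonzero for some $k$, we call
$(\ell_1,\dots,\ell_t;\sigma)$ a \emph{word} of $\varphi$. Its \emph{prefixes}
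are the sequences $(\ell_1,\dots,\ell_i)$ with $1\leq i\leq t$.

The words of a representation are those of its vectors. The words of a form on
$GL(r)$ are defined in the same way, without $\sigma$.

\begin{prop}\label{prop:basic}
\begin{itemize}
\item[(a)] A nonzero automorphic form has at least one word.
\item[(b)] An automorphic form on $G_m$ is square-integrable if and only if all
prefixes of all its words have negative mean.
\item[(c)] Let $\psi$ be an automorphic form on $GL(r)$ with a central
character. Suppose that in each of its words, every proper prefix has smaller
mean than the whole word. Then all words of $\psi$ are segments.
\end{itemize}
\end{prop}

\begin{proof}
Item (a) is \cite[I.3.7]{MW2} and (b) is Langlands' criterion
\cite[I.4.11]{MW2}. In (c), the same criterion shows that a twist of $\psi$ is
square-integrable modulo the centre. The claim is then the description of the
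discrete spectrum of $GL(r)$ in \cite{MW1}.
\end{proof}

\begin{lem}\label{lem:window}
Let $(A,B,C;\sigma)$ be a word of $\varphi$, where $A,B,C$ are possibly empty
sequences of letters.
\begin{itemize}
\item[(a)] If $B$ is not empty, it is a word of an automorphic form $\psi$ on
$GL(|B|)$, with a central character, such that every word $B'$ of $\psi$ is a
permutation of $B$ for which $(A,B',C;\sigma)$ is a word of $\varphi$.
\item[(b)] $(B,C;\sigma)$ is a word of an automorphic form $\psi$ on
$G_{m-|A|}$ such that $(A,w)$ is a word of $\varphi$ for every word $w$ of
$\psi$.
\end{itemize}
\end{lem}

\begin{proof}
For (a), take the normalized constant term of $\varphi$, at a suitable
$k\in K$, along the parabolic subgroup obtained by merging the blocks of $B$.
It is a finite sum of products of automorphic forms on the factors of the Levi
subgroup. On each factor other than $GL(|B|)$, apply a linear functional which
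factors through the cuspidal component indexed by the corresponding entry of
$A$, $C$ or $\sigma$. This gives a form $\psi$ on $GL(|B|)$. By transitivity of
constant terms, each word $B'$ of $\psi$ gives a word $(A,B',C;\sigma)$ of
$\varphi$, and the functionals can be chosen so that $B$ is a word of $\psi$.

Now project $\psi$ onto the forms with cuspidal support $B$
\cite[III.2.6]{MW2}. This retains exactly the words which are permutations of
$B$. Finally write the result as $\sum_i(\deg\det)^i\psi_i$, where the $\psi_i$
have a central character, and keep a $\psi_i$ of which $B$ is a word.

For (b), argue as in the first paragraph, merging the blocks of $B$ and $C$
with the classical factor.
\end{proof}

\begin{lem}\label{lem:standard}
An automorphic form $\varphi$ on $G_m$ which is not square-integrable has a
word $(\Delta_1,\dots,\Delta_t,w)$, with $t\geq1$, in which the $\Delta_i$ are
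segments with means $\gamma_1\geq\dots\geq\gamma_t\geq0$, and $w$ is a word of
a discrete representation of a smaller group $G_{m'}$. One can take for
$\gamma_1$ the largest mean of a prefix of a word of $\varphi$.
\end{lem}

\begin{proof}
Let $\gamma_1$ be this largest mean. By Proposition \ref{prop:basic}(b) we have
$\gamma_1\geq0$. Among the prefixes with mean $\gamma_1$, choose $\Delta_1$ of
least size. Apply Lemma \ref{lem:window}(a) with $A$ empty and $B=\Delta_1$.
The words of the resulting form are prefixes of words of $\varphi$, so their
proper prefixes have mean smaller than $\gamma_1$. By Proposition
\ref{prop:basic}(c), $\Delta_1$ is a segment.

Next apply Lemma \ref{lem:window}(b) with $A=\Delta_1$, obtaining a form
$\psi$. If $\psi$ is square-integrable, it lies in a finite sum of discrete
representations and we are done. Otherwise, the prefixes of the words of $\psi$
have mean at most $\gamma_1$, by the maximality of $\gamma_1$, and we conclude
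by induction on $m$.
\end{proof}

\subsection{The support of a discrete representation}
We write finite multisets of letters additively, and extend $c_v$ to them. The
following statement contains the arithmetic input of the paper.

\begin{prop}\label{prop:Lafforgue}
\begin{itemize}
\item[(a)] If $\tau$ is a unitary letter unramified at $v$, the eigenvalues of
$c_v(\tau)$ have absolute value one.
\item[(b)] A finite multiset of letters is determined by its parameters $c_v$
at almost all places.
\item[(c)] Let $\tau,\tau'$ be unitary letters, unramified outside a finite set
$S$. Then $L^S(x,\tau\times\tilde\tau')$ is a nonzero rational function of
$q^{-x}$. It is finite and nonzero for real $x\geq1$, except for a simple pole
at $x=1$ when $\tau'\cong\tau$.
\item[(d)] For each irreducible cuspidal representation $\sigma$ of $G_m(\bbA)$
there is a multiset of letters $X(\sigma)$, unramified outside $S(\sigma)$,
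with $c_v(X(\sigma))=c_v(\sigma)$ for all $v\notin S(\sigma)$.
\end{itemize}
\end{prop}

\begin{proof}
For (a) and (c) see \cite[Th\'eor\`eme VI.10 and Appendice B]{LL}, and for (b)
see \cite{JS}. For (d), fix an isomorphism
$\overline{\mathbb{Q}}_\ell\cong\bbC$. By \cite{VL} there is a semisimple
$\ell$-adic parameter with values in the dual group, unramified outside
$S(\sigma)$, whose Frobenius classes are the $c_v(\sigma)$. Decompose its
standard representation into irreducible summands. After a twist by a character
of the Galois group of $\mathbb{F}_q$, each summand has a determinant of finite
order. It therefore corresponds to a letter by \cite[Th\'eor\`eme VI.9]{LL}.
\end{proof}

The \emph{support} of a word $w=(\ell_1,\dots,\ell_t;\sigma)$ is
\[
X(w)=X(\sigma)+\sum_i(\ell_i+\tilde\ell_i).
\]
Let $w$ be a word of a discrete representation $\pi$. Filtering the
$w$-component of the constant term by the degree of the polynomials, we see
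that $\pi$ embeds in the representation induced from
$\ell_1\otimes\dots\otimes\ell_t\otimes\sigma$. Hence $X(w)$ is unramified
outside $S(\pi)$ and has the same parameters $c_v$ as $\pi$ there. By
Proposition \ref{prop:Lafforgue}(b) it does not depend on $w$. We denote it by
$X(\pi)$.

\begin{defn}
For a finite multiset of letters $X$ and $z\in\bbR$, let $X_z$ be the multiset
of the types of its letters of exponent $z$. The \emph{jump} of $X$ at $z$ is
\[
V_z(X)=X_z-X_{z+1},
\]
taken in the free abelian group on the unitary letters. Its dimension is the
corresponding signed sum of sizes. We put $V_z(\pi)=V_z(X(\pi))$.
\end{defn}

A segment $\tau[a,b]$ has just two nonzero jumps, namely $\tau$ at $b$ and
$-\tau$ at $a-1$.

The multiset $c_v(\pi)$ is stable under $u\mapsto u^{-1}$. Since $\pi_v$ is
unitary, it is also stable under $u\mapsto\bar u^{-1}$. For $X=X(\pi)$,
Proposition \ref{prop:Lafforgue}(a) and (b) therefore give
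\begin{equation}\label{eq:symmetry}
X_{-z}=\tilde X_z,\qquad X_{-z}=X_z.
\end{equation}

\subsection{Local unitarity}
Let $2c\in\bbZ_{\geq0}$. A multiset of complex numbers is
\emph{$c$-admissible} if it is the spectrum of an element of a compact
orthogonal or symplectic group, where the group is chosen so that the tensor
product of its standard representation with $\Sym^{2c}$ has the same type as
$\dG_m$. This condition depends only on $c$ modulo $\bbZ$.

We use the following part of the classification of the unramified unitary dual,
due to Barbasch and Moy \cite{BM,B} and, in the form needed here, to Mui\'c and
Tadi\'c \cite{MT}.

\begin{prop}[\cite{MT}]\label{prop:unitary}
The eigenvalues of the Satake parameter of an irreducible unramified unitary
representation of $G_m(F_v)$ can be partitioned into strings
\[
\{\,u\,q_v^{-z}\mid z=\alpha-c,\ \alpha-c+1,\dots,\ \alpha+c\,\},
\]
with $|u|=1$, $2c\in\bbZ_{\geq0}$ and $-1<\alpha<1$, in such a way that, for
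each $c$, the numbers $u$ of the strings with this $c$ and with $\alpha=0$ form
a $c$-admissible multiset.
\end{prop}

In the language of \cite{MT}, the strings with $\alpha=0$ form the parameter of
the negative representation, and the other $\alpha$ are the exponents of the
complementary series, up to sign. We call $\alpha+c$ the \emph{upper end} and
$\alpha-c$ the \emph{lower end} of a string.

\begin{cor}\label{cor:ends}
Let $\pi$ be discrete, $v\notin S(\pi)$ and $z\geq0$. Then $c_v(V_z(\pi))$ is
the multiset of the numbers $u$ of the strings of $\pi_v$ with upper end $z$,
and also of those with lower end $-z$. In particular $\dim V_z(\pi)\geq0$.
\end{cor}

\begin{proof}
The eigenvalues of $c_v(\pi)$ of absolute value $q_v^{-z}$ form the multiset
$q_v^{-z}c_v(X_z)$. Thus a string contributes to $c_v(X_z)-c_v(X_{z+1})$
positively if its upper end is $z$, negatively if its lower end is $z+1$, and
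not otherwise. The second case does not occur, since lower ends are smaller
than $1$. For the other assertion, note that $V_z(\pi)=X_{-z}-X_{-z-1}$ by
(\ref{eq:symmetry}), and that upper ends are larger than $-1$.
\end{proof}

\section{Eisenstein series and square-integrable residues}\label{s:Eis}

Let $\pi$ be a discrete representation of $G_m$ and $\tau$ a unitary letter of
size $r$. Let $I(s)$ be the representation of $G_{m+r}(\bbA)$ obtained by
normalized induction from the representation $\tau|\det|^s\otimes\pi$ of the
Levi subgroup $GL(r)\times G_m$. For a section $f$ of $I(s)$ whose restriction
to $K$ does not depend on $s$, we have the Eisenstein series $E(f,s)$ and the
standard intertwining operator $M(s)f$. The latter takes values in the
representation induced from $\tilde\tau|\det|^{-s}\otimes\pi$. Both are
meromorphic in $s$ \cite[VI.2.1]{MW2}. A \emph{polar coefficient} of $E(f,s)$
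at $s_0$ is the coefficient of a negative power of $s-s_0$ in its Laurent
expansion. It is an automorphic form.

\subsection{Constant terms}
\begin{lem}\label{lem:insert}
Let $s_0>0$ be real.
\begin{itemize}
\item[(a)] Every word of a polar coefficient of $E(f,s)$ at $s_0$ is obtained
from a word of $\pi$ by inserting one letter. This is either
$\tilde\tau[-s_0]$, in any position, or $\tau[s_0]$, in a position other than
the first.
\item[(b)] Suppose that no word of $\pi$ begins with a letter of exponent
$-s_0$. Then the order of the pole of $E(f,s)$ at $s_0$ is at least that of
$M(s)f$.
\end{itemize}
\end{lem}

\begin{proof}
For large $\re s$, the Bruhat decomposition writes the constant term of
$E(f,s)$ along a standard parabolic subgroup with Levi factor $L$ as a sum of
Eisenstein series on $L$, indexed by minimal double coset representatives $x$
in the Weyl group (see \cite[II.1.7]{MW2}, and \cite{BL} for non-cuspidal
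data). Only the terms with $x^{-1}Lx\subseteq GL(r)\times G_m$ can have a
cuspidal part. As $\tau$ is cuspidal, we then need
$x^{-1}Lx=GL(r)\times L'$, and the cuspidal part is the intertwining integral
for $x$ applied to the cuspidal part of a constant term of $f$. The element $x$
keeps the positive roots of $G_m$ positive. So it only moves the block $GL(r)$
to some position among the blocks of $L'$, and possibly dualizes it.

The cuspidal parts of the constant terms of $E(f,s)$ are therefore finite sums
of terms, indexed by the insertions of $\tau|\det|^s$ or
$\tilde\tau|\det|^{-s}$ into words of $\pi$. Up to the twist by $|\det|^{\pm s}$,
each term varies in a fixed finite-dimensional space. Different insertions give
different words for generic $s$, so each term extends meromorphically. Its
Laurent coefficients at $s_0$ lie in the component of the word obtained by
setting $s=s_0$.

The terms with $\tau|\det|^s$ in the first position come from $f$ itself and
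are entire. This proves (a). The terms with $\tilde\tau|\det|^{-s}$ in the
first position come from $M(s)f$. By Proposition \ref{prop:basic}(a), one of
them has a pole of the same order as $M(s)f$. Under the hypothesis of (b), no
other kind of term specializes to a word beginning with the exponent $-s_0$.
Hence this pole is not cancelled.
\end{proof}

\begin{lem}\label{lem:first}
If $s_0>0$ and $V_{s_0}(\pi)=0$, then no word of $\pi$ begins with a letter of
exponent $-s_0$.
\end{lem}

\begin{proof}
Fix $v\notin S(\pi)$. If there were such a word, $\pi_v$ would embed in a
representation induced from an unramified datum whose first factor is a
tempered representation twisted by $|\det|^{-s_0}$. The normalized Jacquet
module of $\pi_v$ along the Borel subgroup would then contain a character whose
first coordinate has exponent $-s_0$. We show that there is no such character.

Write $\pi_v$ as the unramified subquotient of the principal series of
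$\chi_1\otimes\dots\otimes\chi_m$, where all the $\chi_i$ have exponent
$\leq0$. By hypothesis and (\ref{eq:symmetry}) we have $X_{-s_0}=X_{-s_0-1}$.
So all the $\chi_i$ of exponent $-s_0$ can be put into disjoint pairs
$(\chi|\cdot|^{-1},\chi)$. It follows that $\pi_v$ is a subquotient of the
representation induced from a one-dimensional representation of a Levi subgroup
$GL(2)^a\times GL(1)^{m-2a}$, with one factor $GL(2)$ for each pair.

By the geometric lemma \cite{BZ}, the first coordinate of a character in the
Jacquet module of this induced representation is either $\chi_i^{\pm1}$ for an
unpaired $\chi_i$, or $\chi|\cdot|^{-1}$ or $\chi^{-1}$ for one of the pairs.
None of these has exponent $-s_0$.
\end{proof}

\subsection{Square-integrability of the polar coefficients}
\begin{prop}\label{prop:L2}
Let $y\geq0$ and $s_0=y+1$. Suppose that $V_z(\pi)=0$ for $y<z\leq y+1$. Then
$E(f,s)$ has at most a simple pole at $s_0$, and its residue is
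square-integrable.
\end{prop}

\begin{proof}
Suppose that some polar coefficient is not square-integrable, and let
$(\Delta_1,\dots,\Delta_t,w)$ be its word given by Lemma \ref{lem:standard}. By
Lemma \ref{lem:insert}(a), deleting one inserted letter leaves a word of $\pi$,
all of whose prefixes have negative mean. Since $\Delta_1$ has mean
$\gamma_1\geq0$, the inserted letter must belong to $\Delta_1$ and must be
$\tau[s_0]$. It is not in the first position. So $\Delta_1=\tau[a,b]$ with
$a\leq s_0\leq b$, and the other letters of $\Delta_1$ form a nonempty prefix
$\Delta'$ of a word of $\pi$.

We claim that $b=s_0$. Suppose not. Consider two adjacent letters
$\tau[z],\tau[z']$ of $\Delta'$, in this order, with $z<s_0<z'$. Exchanging
them gives another word of $\pi$. Otherwise Lemma \ref{lem:window}(a) would
give a form on $GL(2r)$ whose only word is $(\tau[z],\tau[z'])$, and this
contradicts Proposition \ref{prop:basic}(c) because $z'-z\geq2$. After finitely
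many exchanges we reach a word of $\pi$ whose first letter has exponent larger
than $s_0$. This is impossible, and the claim follows.

Thus $\Delta'=\tau[a,y]$. Its mean is negative and that of $\Delta_1$ is not,
so
\[
y<-a\leq y+1,\qquad 0\leq\gamma_t\leq\dots\leq\gamma_1<\tfrac12.
\]
Computing the support of our word in two ways, we get
\begin{equation}\label{eq:twoways}
X(\pi)+\tau[s_0]+\tilde\tau[-s_0]=X(w)+\sum_{i=1}^t(\Delta_i+\tilde\Delta_i).
\end{equation}
Apply the additive function $d(X)=\sum_{y<z\leq y+1}\dim V_z(X)$. On the left
of (\ref{eq:twoways}) it takes the value $r$, by the hypothesis on $\pi$. On
the right, $d(X(w))\geq0$ by Corollary \ref{cor:ends}. The segments $\Delta_i$
and $\tilde\Delta_i$ have mean smaller than $1/2$, so their negative jumps lie
at negative values of $z$, and $d$ is nonnegative on each of them. Finally,
$\Delta_1$ and $\tilde\Delta_1$ have their positive jumps at $y+1$ and at $-a$,
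so $d(\Delta_1)=d(\tilde\Delta_1)=r$. We obtain $r\geq2r$, a contradiction.
Hence all polar coefficients are square-integrable.

It remains to see that the pole is simple. Choose a place $v$ at which $f$ is
spherical, and an integer $j\geq1$ with $e:=\tr(c_v(\tau)^j)\neq0$. Let $T$ be
the Hecke operator at $v$ with Satake transform $c\mapsto\tr(c^j)$. It acts on
$E(f,s)$ by the scalar
\[
\lambda(s)=e\,q_v^{-js}+\bar e\,q_v^{js}+\tr(c_v(\pi)^j),
\]
and $\lambda'(s_0)\neq0$ because $s_0>0$. If the pole had order $h\geq2$, the
two leading Laurent coefficients would satisfy
\[
(T-\lambda(s_0))E_{-h}=0,\qquad
(T-\lambda(s_0))E_{1-h}=\lambda'(s_0)E_{-h}\neq0.
\]
Both are square-integrable, and $T$ is a normal operator on the $K_v$-invariant
square-integrable functions. This is a contradiction.
\end{proof}

\subsection{Rewriting the intertwining operator}
Let $S$ be a finite set of places outside which $\pi$ and $\tau$ are
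unramified, and let $f=\otimes_vf_v$ be spherical outside $S$. By the formula
of Gindikin--Karpelevich and Langlands \cite{La},
\begin{equation}\label{eq:GK}
M(s)f=\frac{L^S(s,\tau\times\pi)}{L^S(s+1,\tau\times\pi)}\cdot
\frac{L^S(2s,\tau,R)}{L^S(2s+1,\tau,R)}\cdot
\Big(\bigotimes_{v\in S}M_v(s)f_v\Big)\otimes f^S.
\end{equation}
Here $f^S$ is a nonzero spherical vector, and $R$ is $\Sym^2$ for $SO(2m+1)$
and $\Lambda^2$ otherwise. The unnormalized local operators $M_v(s)$ are
meromorphic and vanish nowhere: for every $s_0$ there is an $f_v$ such that
$M_v(s)f_v$ has a pole or a nonzero value at $s_0$ \cite[IV.1]{W}. This is all
we shall need at the ramified places.

We extend $L^S(x,\tau\times\,\cdot\,)$ multiplicatively to integral
combinations of letters.

\begin{lem}\label{lem:telescope}
We have
\[
\frac{L^S(s,\tau\times\pi)}{L^S(s+1,\tau\times\pi)}
=\prod_{z\in\bbR}L^S\big(s-z,\tau\times\tilde V_z(\pi)\big).
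\]
\end{lem}

\begin{proof}
By (\ref{eq:symmetry}) the numerator is
$\prod_zL^S(s-z,\tau\times\tilde X_z)$. After shifting $z$ by one, the
denominator is $\prod_zL^S(s-z,\tau\times\tilde X_{z+1})$.
\end{proof}

\subsection{Raising a jump}
Fix a finite set of places $S$ and a finite set $\cT$ of unitary letters
unramified outside $S$. A discrete representation $\pi$ of any group of our
series is called \emph{$(S,\cT)$-controlled} if $S(\pi)\subseteq S$ and all
types in $X(\pi)$ belong to $\cT$. A nonzero rational function of $q^{-x}$ has
only finitely many real zeroes and poles. So we can fix $D\geq2$ such that
\begin{equation}\label{eq:D}
L^S(x,\tau\times\tilde\tau')\neq0,\infty
\quad\text{for all $\tau,\tau'\in\cT$ and all real $x\leq1-D$.}
\end{equation}

\begin{prop}\label{prop:push}
Let $\pi$ be $(S,\cT)$-controlled and let $y\geq0$. Suppose that $V_z(\pi)=0$
for $y<z<y+D$, and that $\tau$ has positive multiplicity in $V_y(\pi)$. Then
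this multiplicity is one, $\tau$ is self-dual, and there is an
$(S,\cT)$-controlled discrete representation $\pi'$ with
\[
X(\pi')=X(\pi)+\tau[y+1]+\tau[-y-1].
\]
In particular $V_y(\pi')=V_y(\pi)-\tau$ and $V_{y+1}(\pi')=\tau$, and all other
jumps at $z\geq0$ are unchanged.
\end{prop}

\begin{proof}
Let $h\geq1$ be the multiplicity, and note that $\tau\in\cT$. Put $s_0=y+1$,
and consider the factors in Lemma \ref{lem:telescope} at $s=s_0$. By
Proposition \ref{prop:Lafforgue}(c), those with $z<y$ are finite and nonzero,
and the one with $z=y$ has a pole of order exactly $h$. Those with $y<z<y+D$
are equal to $1$. Those with $z\geq y+D$ are finite and nonzero by
(\ref{eq:D}). The second quotient in (\ref{eq:GK}) is also finite and nonzero,
since its Euler products converge absolutely by Proposition
\ref{prop:Lafforgue}(a).

Hence there is an $f$, spherical outside $S$, such that $M(s)f$ has a pole of
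order at least $h$ at $s_0$. By Lemmas \ref{lem:first} and
\ref{lem:insert}(b), so does $E(f,s)$. Proposition \ref{prop:L2} shows that
$h=1$ and that the residue is a nonzero square-integrable form.

This form generates a finite sum of discrete representations. Let $\pi'$ be one
of them. It is unramified outside $S$, and by Lemma \ref{lem:insert}(a)
\[
X(\pi')=X(\pi)+\tau[s_0]+\tilde\tau[-s_0].
\]
The second identity of (\ref{eq:symmetry}) holds for both $\pi$ and $\pi'$, and
therefore $\tilde\tau\cong\tau$.
\end{proof}

\begin{rem}
Property (\ref{eq:D}) fails over a number field, where the Archimedean factors
produce zeroes arbitrarily far to the left.
\end{rem}

\section{Proof of Theorems \ref{thm:Speh} and \ref{thm:AR}: Separation of the
jumps}\label{s:proof}

Let $\pi$ be a discrete representation of $G_m$, with $m\geq1$. Put $S=S(\pi)$,
let $\cT$ be the set of types in $X(\pi)$, and choose $D$ as in (\ref{eq:D}).

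\begin{prop}\label{prop:separate}
There are pairwise distinct pairs $(\tau_1,y_1),\dots,(\tau_n,y_n)$, with
$\tau_j\in\cT$ self-dual and $y_j\geq0$, and an $(S,\cT)$-controlled discrete
representation $\pi^*$, such that for all $z\geq0$
\[
V_z(\pi)=\sum_{j:\,y_j=z}\tau_j,\qquad V_z(\pi^*)=\sum_{j:\,B_j=z}\tau_j.
\]
Here $B_j\in y_j+\bbZ$, $B_j>2$, and $|B_i-B_j|>2$ for $i\neq j$.
\end{prop}

\begin{proof}
Let $Y\geq0$ be the largest exponent in $X(\pi)$, so that $V_z(\pi)=0$ for
$z>Y$. For $1\leq j\leq N$ put $H_j=Y+(N+1-j)(D+1)$. We construct controlled
representations $\pi_0=\pi,\pi_1,\pi_2,\dots$. On $z\geq0$, the jumps of
$\pi_j$ will be obtained from those of $\pi_{j-1}$ by moving a self-dual
$\tau_j$ of multiplicity one from a position $y_j\leq Y$ to the position
$B_j\in(y_j+\bbZ)\cap[H_j,H_j+1)$.

Suppose that $\pi_{j-1}$ has been constructed. If all its jumps in $[0,Y]$
vanish, we stop. Otherwise let $y_j$ be the largest position in $[0,Y]$ of a
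nonzero jump. This jump has nonnegative dimension by Corollary \ref{cor:ends},
so some $\tau_j$ has positive multiplicity in it. The pair $(\tau_j,y_j)$
differs from the earlier ones, whose multiplicities have become zero. Moreover,
$\tau_j$ has positive multiplicity in $V_{y_j}(\pi)$, so the letter
$\tau_j[y_j]$ occurs in $X(\pi)$. As $X(\pi)$ has at most $N$ letters, we have
$j\leq N$.

The only nonzero jumps of $\pi_{j-1}$ above $y_j$ are at $B_1,\dots,B_{j-1}$,
and these numbers are at least $H_j+D+1$. We can therefore apply Proposition
\ref{prop:push} to $\tau_j$ at the positions $y_j,y_j+1,\dots,B_j-1$ in
succession, since all of them are smaller than $H_j$. The first application
shows that $\tau_j$ is self-dual and has multiplicity one. The last one
produces $\pi_j$.

The process stops after $n\leq N$ steps. We put $\pi^*=\pi_n$, and both
formulas follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Speh}}
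Let $v\notin S$, and partition $c_v(\pi^*)$ into strings as in Proposition
\ref{prop:unitary}. By Corollary \ref{cor:ends}, there are strings with upper
end $B_j$, and their numbers $u$ form the multiset $c_v(\tau_j)$. Such a string
has lower end $2\alpha-B_j$, which is negative. By the same corollary, this
lower end equals $-B_i$ for some $i$. Since $|2\alpha|<2$, we get $i=j$ and
$\alpha=0$. The strings with upper end $B_j$ are thus exactly those with
$\alpha=0$ and $c=B_j$. As $y_j\in B_j+\bbZ$, we conclude that
\begin{equation}\label{eq:admissible}
2y_j\in\bbZ,\qquad c_v(\tau_j)\text{ is $y_j$-admissible for all }v\notin S.
\end{equation}

Now return to $X=X(\pi)$. For $z\geq0$ we have
$X_z=\sum_{i\geq0}V_{z+i}(\pi)$, which is the sum of the $\tau_j$ with
$y_j-z\in\bbZ_{\geq0}$. Together with $X_{-z}=X_z$ and $2y_j\in\bbZ$, this
gives
\[
X(\pi)=\sum_{j=1}^n\tau_j[-y_j,y_j].
\]
This is the theorem, with $b_j=2y_j+1$. \qed

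\subsection{Proof of Theorem \ref{thm:AR}}
By (\ref{eq:admissible}), we can give each $\bbC^{r_j}$ a nondegenerate
symmetric or alternating form such that the product form on
$\bigoplus_j\bbC^{r_j}\otimes\Sym^{b_j-1}$ has the type of $\dG_m$. Identify
this space isometrically with the standard representation, and let $\rho$ be
the action of $SL(2,\bbC)$ on the second factors.

For $v\notin S$, choose by (\ref{eq:admissible}) an isometry $k_j$ of
$\bbC^{r_j}$ which lies in a compact group and has spectrum $c_v(\tau_j)$. The
isometry $k=\bigoplus_jk_j\otimes1$ commutes with $\rho$. By Theorem
\ref{thm:Speh}, the element $k\rho(\diag(q_v^{1/2},q_v^{-1/2}))$ has the same
eigenvalues as $c_v(\pi)$. In particular $\det k=1$, so $k\in\dG_m$. Semisimple
isometries with the same eigenvalues are conjugate in the full isometry group,
and hence in $\dG_m$ when this group is symplectic or odd orthogonal. \qed

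\subsection{Proof of the corollaries}
By \cite[VI.2.1]{MW2}, the $L^2$-space is a sum of direct integrals of
representations unitarily induced from the discrete spectra of the Levi
subgroups. By \cite{MW1}, each general linear factor of such a Levi subgroup
contributes a segment $\tau[-c,c]$, with $\tau$ unitary, together with its
dual. By Proposition \ref{prop:Lafforgue}(a) and Theorem \ref{thm:AR}, the
Satake parameters of the induced representations lie in
$\bigcup_\rho\Xi_v(\rho)$. This is a compact set of conjugacy classes, so
Corollary \ref{cor:L2} follows.

In Corollary \ref{cor:elliptic}, temperedness at one unramified place forces
all $b_j$ to be $1$. Then $X(\pi)$ has no letter of negative exponent. By
Proposition \ref{prop:basic}(b) the words of $\pi$ contain no letters, so $\pi$
is cuspidal. The standard representation of its parameter is the sum of the
pairwise distinct self-dual irreducible representations corresponding to the
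$\tau_j$. The centralizer is therefore contained in $\{\pm1\}^n$. \qed

\section{The case $G_m=SO(2m)$}\label{s:even}

Let $\theta$ be the automorphism of $G_m$ which exchanges the last two simple
roots and is induced by an element of $O(2m)$. Every standard parabolic
subgroup, or its image under $\theta$, is the stabilizer of a part of the
standard isotropic flag, with Levi factor
$GL(r_1)\times\dots\times GL(r_t)\times G_{m_0}$ and $m_0\neq1$. We define the
words of $\varphi$ by using these stabilizers, for both $\varphi$ and
$\varphi\circ\theta$. Supports are not affected by $\theta$. The preceding
proofs apply with the following modifications.

\begin{enumerate}
\item Proposition \ref{prop:basic}(b) remains true. The only new case is that
of a word $(A,\chi[z])$ with $m_0=0$ and $\chi$ of size one. Then
$(A,\tilde\chi[-z])$ is also a word. The conditions of Langlands' criterion at
the last two simple roots say that these two words have negative mean, and they
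imply that $A$ has negative mean.

\item In Lemma \ref{lem:standard}, if $|\Delta_1|=m-1$, we do not use Lemma
\ref{lem:window}(b). By (1) there is then a word $(\Delta_1,\chi[z])$ with
$z\geq0$, and $z\leq\gamma_1$ by maximality. We take $\Delta_2=\chi[z]$ and
$m'=0$.

\item Proposition \ref{prop:unitary} is proved in \cite{MT} for $O(2m)$. We
apply it to the unramified constituent of the unitary representation of
$O(2m,F_v)$ induced from $\pi_v$.

\item In Section \ref{s:Eis} we have $m\geq2$. The Weyl elements which dualize
the block $GL(r)$ may also act on $G_m$ by $\theta$. Thus $M(s)$ may replace
$\pi$ by $\pi\circ\theta$. These two representations have the same words, so
Lemma \ref{lem:insert} is unchanged.

\item In Lemma \ref{lem:first}, we may have to replace $\pi_v$ by
$\pi_v\circ\theta$ in order to make all exponents nonpositive. Since $m\geq2$,
this does not change the first coordinates of the characters in the Jacquet
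module.
\end{enumerate}

This completes the proof for all three series.

\begin{thebibliography}{MW2}

\bibitem[A1]{A1} Arthur, J.,
{\it Unipotent automorphic representations: conjectures,}
Ast\'erisque {\bf 171--172} (1989), 13--71.

\bibitem[A2]{A2} Arthur, J.,
{\it The endoscopic classification of representations: orthogonal and
symplectic groups,} Colloquium Publications {\bf 61}, Amer. Math. Soc., 2013.

\bibitem[B]{B} Barbasch, D.,
{\it The unitary spherical spectrum for split classical groups,}
J. Inst. Math. Jussieu {\bf 9} (2010), 265--356.

\bibitem[BM]{BM} Barbasch, D., Moy, A.,
{\it Unitary spherical spectrum for $p$-adic classical groups,}
Acta Appl. Math. {\bf 44} (1996), 3--37.

\bibitem[BL]{BL} Bernstein, J., Lapid, E.,
{\it On the meromorphic continuation of Eisenstein series,}
J. Amer. Math. Soc. {\bf 37} (2024), 187--234.

\bibitem[BZ]{BZ} Bernstein, I.N., Zelevinsky, A.V.,
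{\it Induced representations of reductive $p$-adic groups I,}
Ann. Sci. \'Ecole Norm. Sup. {\bf 10} (1977), 441--472.

\bibitem[CH]{CH} Ciubotaru, D., Harris, M.,
{\it On the generalized Ramanujan and Arthur conjectures over function fields,}
preprint (2023).

\bibitem[Cl]{Cl} Clozel, L.,
{\it Spectral theory of automorphic forms,}
in Automorphic forms and applications, IAS/Park City Math. Ser. {\bf 12},
Amer. Math. Soc., 2007.

\bibitem[DHO]{DHO} De Martino, M., Heiermann, V., Opdam, E.,
{\it On the unramified spherical automorphic spectrum,} arXiv:1512.08566.

\bibitem[Fr]{Fr} Franke, J.,
{\it Harmonic analysis in weighted $L_2$-spaces,}
Ann. Sci. \'Ecole Norm. Sup. {\bf 31} (1998), 181--279.

\bibitem[GLR]{GLR} Gaitsgory, D., Lafforgue, V., Raskin, S.,
{\it Tempered vs generic automorphic functions and the canonical filtration on
automorphic functions,} arXiv:2603.26925 (2026).

\bibitem[JS]{JS} Jacquet, H., Shalika, J.A.,
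{\it On Euler products and the classification of automorphic forms II,}
Amer. J. Math. {\bf 103} (1981), 777--815.

\bibitem[JLZ]{JLZ} Jiang, D., Liu, B., Zhang, L.,
{\it Poles of certain residual Eisenstein series of classical groups,}
Pacific J. Math. {\bf 264} (2013), 83--123.

\bibitem[KO]{KO} Kazhdan, D., Okounkov, A.,
{\it On the unramified Eisenstein spectrum,} arXiv:2203.03486 (2022).

\bibitem[K]{K} Kim, H.H.,
{\it Langlands--Shahidi method and poles of automorphic $L$-functions:
application to exterior square $L$-functions,}
Canad. J. Math. {\bf 51} (1999), 835--849.

\bibitem[LL]{LL} Lafforgue, L.,
{\it Chtoucas de Drinfeld et correspondance de Langlands,}
Invent. Math. {\bf 147} (2002), 1--241.

\bibitem[VL]{VL} Lafforgue, V.,
{\it Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands
globale,} J. Amer. Math. Soc. {\bf 31} (2018), 719--891.

\bibitem[La]{La} Langlands, R.P.,
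{\it Euler products,} Yale University Press, 1971.

\bibitem[Lo]{Lo} Lomel\'i, L.A.,
{\it Functoriality for the classical groups over function fields,}
Int. Math. Res. Not. (2009), 4271--4335.

\bibitem[M1]{M1} Moeglin, C.,
{\it Paquets d'Arthur pour les groupes classiques; point de vue combinatoire,}
preprint (2006).

\bibitem[M2]{M2} Moeglin, C.,
{\it Formes automorphes de carr\'e int\'egrable non cuspidales,}
Manuscripta Math. {\bf 127} (2008), 411--467.

\bibitem[MW1]{MW1} Moeglin, C., Waldspurger, J.-L.,
{\it Le spectre r\'esiduel de $GL(n)$,}
Ann. Sci. \'Ecole Norm. Sup. {\bf 22} (1989), 605--674.

\bibitem[MW2]{MW2} Moeglin, C., Waldspurger, J.-L.,
{\it Spectral decomposition and Eisenstein series,}
Cambridge Tracts in Mathematics {\bf 113}, Cambridge University Press, 1995.

\bibitem[MT]{MT} Mui\'c, G., Tadi\'c, M.,
{\it Unramified unitary duals for split classical $p$-adic groups; the topology
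and isolated representations,}
in On certain $L$-functions, Clay Math. Proc. {\bf 13}, Amer. Math. Soc., 2011,
pp. 375--438.

\bibitem[O1]{O1} OpenAI,
{\it Ramanujan--Arthur decompositions of cuspidal functions at full finite
level,} preprint, September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI,
{\it Global Arthur enhancements of cuspidal excursion parameters,}
preprint, October 2026, github.com/openai/math.

\bibitem[ST]{ST} Sawin, W., Templier, N.,
{\it On the Ramanujan conjecture for automorphic forms over function fields I.
Geometry,} J. Amer. Math. Soc. {\bf 34} (2021), 653--746.

\bibitem[W]{W} Waldspurger, J.-L.,
{\it La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es
Harish-Chandra),} J. Inst. Math. Jussieu {\bf 2} (2003), 235--333.

\end{thebibliography}
\end{document}
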